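# Nonamenable Spin Glasses Have Infinitely Many States

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Edwards–Anderson spin glass with i.i.d. Gaussian couplings on a Cayley graph of a nonamenable group. We prove that at every sufficiently low positive temperature it has infinitely many pure states almost surely. If the group is sofic, there are uncountably many pure states and uncountably many ground states, and periodic boundary conditions give zero weight to each of them. On a nonamenable direct product, no finite set of ground states can be selected in a way that respects the symmetries of the model.

## 1. Introduction

Two basic questions about the short-range spin glass of Edwards and Anderson (1975) are whether it has a phase transition, and whether at low temperature it has more than one pair of states. The droplet theory of Fisher and Huse (1988) predicts a single pair, exchanged by flipping all spins, while mean-field theory predicts infinitely many. In this note we answer both questions on every nonamenable Cayley graph.

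**Definitions.** Let $G=(V,E)$ be a Cayley graph, of degree $d$, of an infinite finitely generated group $\Gamma$ with identity $o$. Let $J=(J_e)_{e\in E}$ be independent standard Gaussians. For $\sigma\in\Omega=\{\pm1\}^V$ and $e=\{x,y\}$, write $\sigma_e=\sigma_x\sigma_y$.

**(i)** A *Gibbs state* at inverse temperature $\beta<\infty$ is a probability measure on $\Omega$ with the following property. For each finite $W\subset V$, the conditional law of the spins in $W$ given the others is proportional to $\exp(\beta\sum J_e\sigma_e)$, the sum being over edges that meet $W$. The extremal Gibbs states are called *pure*.

**(ii)** A *ground state* is a configuration with $\sum_{e\in\partial W}J_e\sigma_e\ge0$ for every finite $W$, where $\partial W$ is the edge boundary. A pure state at $\beta=\infty$ is the point mass at a ground state.

Let $\rho$ be the norm on $\ell^2(V)$ of the transition operator $P$ of simple random walk. By Kesten (1959), $\Gamma$ is nonamenable iff $\rho<1$. In that case put
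$$\beta_0=\frac{\sqrt\rho}{1-\sqrt\rho}.$$

**Theorem 1.1.** *Let $G$ be a Cayley graph of a nonamenable group. For every finite $\beta>\beta_0$, there are a.s. infinitely many pure states.*

The next theorem includes zero temperature. It concerns *periodic states*, the limits of the model on finite graphs that approximate $G$; these are defined in Section 2. They exist whenever $\Gamma$ is sofic, for instance when $\Gamma$ is a linear group.

**Theorem 1.2.** *Let $G$ be a Cayley graph of a nonamenable sofic group, and let $\beta_0<\beta\le\infty$. For every periodic state, the decomposition into pure states a.s. has no atoms. In particular, there are a.s. uncountably many pure states at $\beta$, and uncountably many ground states.*

Thus the single-pair picture fails on $T\times\mathbb Z$, where $T$ is a regular tree of degree at least 3, and on Cayley graphs of lattices in hyperbolic space of any dimension.

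For products we can say more. The group $\Gamma$ acts on couplings and spins by left translation. Each $s\in\Omega$ acts by the *gauge transformation* $\sigma\mapsto s\sigma$, $J\mapsto J^s$, where $J^s_e=s_eJ_e$.

**Definition.** A *covariant family* is a measurable map that assigns to $J$ a finite nonempty set $F(J)$ of probability measures on $\Omega$, none of them invariant under the flip $\sigma\mapsto-\sigma$, such that for each $\gamma\in\Gamma$ and $s\in\Omega$,
$$F(\gamma J)=\gamma F(J)\quad\text{and}\quad F(J^s)=sF(J)\qquad\text{a.s.}$$

**Theorem 1.3.** *Let $X$ and $Y$ be infinite Cayley graphs, with $X$ nonamenable. Then $X\times Y$ has no covariant family. In particular, it a.s. has infinitely many ground states.*

To our knowledge, both opening questions are unresolved on $\mathbb Z^k$ for $k\ge3$, and our method does not apply there. See Arguin and Damron (2014), Newman, Read and Stein (2022) and Chatterjee (2023).

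On nonamenable graphs, the earlier results centre on trees, where there is no frustration. Chayes, Chayes, Sethna and Thouless (1986) established the phase transition on regular trees; see also the survey of Lyons (2000). Tessler (2010) found infinitely many ground states on trees and certain other graphs, and Bäumler (2019) settled the question for all trees. Many states are also known in some other glassy models, with long-range couplings (Gandolfi, Newman and Stein 1993) or built from expander codes (Placke et al. 2025). We know of no earlier proof even of a phase transition for the present model on general nonamenable Cayley graphs.

Our tool for products comes from Pemantle and Peres (2000), who proved that a nonamenable product has no invariant random spanning tree. They follow the tree around a rectangle whose horizontal sides lie in two distant layers. The four paths must cancel, so the vertical side barely changes as it moves along the nonamenable factor, which is impossible. We replace tree paths by permutations that transport states from one vertex to another. This proves Theorem 1.3. For Theorems 1.1 and 1.2 there is no second factor, and we compare two slightly different copies of the couplings, which resemble the two layers.

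Variants of the rectangle argument appear in Peres (2000) and Gaboriau and Tucker-Drob (2016). Theorem 1.3 could also be derived from the cocycle superrigidity theorem of Popa (2008). Lemma 4.3 adapts the proof of disorder chaos in Chatterjee (2023).

Section 2 discusses boundary conditions. Section 3 contains a spectral lemma and uses it to break the flip symmetry. In Section 4 we prove a statement that yields all three theorems.

## 2. Periodic and free boundary conditions

Label the directed edges of $G$ by generators. A vertex of another labelled graph is *$R$-good* if its ball of radius $R$ is isomorphic, with labels, to the ball $B(o,R)$ in $G$. *Finite models* of $G$ are finite labelled graphs $G_n=(V_n,E_n)$, with degrees at most $d$, such that for every $R$ the proportion of $R$-good vertices tends to 1. The group $\Gamma$ is *sofic* if finite models exist. The tori of the Euclidean theory correspond to Cayley graphs of finite quotients of $\Gamma$.

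Put independent Gaussian couplings on $G_n$, and sample spins from the Gibbs measure. When $\beta=\infty$, sample uniformly among the configurations of least energy. View the result from a uniformly chosen vertex, and let $(J,\sigma)$ be a subsequential limit in law. We call the conditional law $\nu_J$ of $\sigma$ given $J$ a **periodic state**. It is the barycenter of a metastate of Aizenman and Wehr (1990).

The law of $(J,\sigma)$ is invariant under translations and gauge transformations. Since the definitions in Section 1 are local, $\nu_J$ is a Gibbs state, or is carried by ground states when $\beta=\infty$.

Ferromagnets on hyperbolic lattices also have many pure states, produced by isolated interfaces; see D'Achille, Coquille and Le Ny (2025). The states in Theorem 1.2 are of a different kind. Take $\beta=\infty$ and sample $\sigma,\sigma'$ independently from $\nu_J$. Then $\{e:\sigma_e\ne\sigma'_e\}$ is a.s. nonempty and has a translation-invariant law. So the two ground states disagree on a positive density of edges.

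On a tree, the two configurations with $\sigma_e=\operatorname{sgn}J_e$ for all $e$ form a covariant family, and they are the limit of the ground states with free boundary conditions. Products behave differently.

**Corollary 2.1.** *Let $G=X\times Y$ be as in Theorem 1.3. For a finite connected set $W$, let $\pm\sigma^W$ be the configurations of least energy on the subgraph induced by $W$. Then there are finite connected sets $W_k\uparrow V$ and an edge $e$ such that $\sigma_e^{W_k}$ does not converge in probability.*

*Proof.* Suppose that convergence always holds. Interlacing two exhaustions shows that the limits do not depend on the exhaustion. They therefore define a pair of configurations that is covariant under translations and gauge transformations, contrary to Theorem 1.3. ∎

Any spanning tree that is an equivariant function of $(|J_e|)$ gives a covariant pair, by setting $\sigma_e=\operatorname{sgn}J_e$ on its edges. So Theorem 1.3 also recovers the result of Pemantle and Peres that the free minimal spanning forest of such a product is disconnected. Minimal spanning forests govern the highly disordered model of Newman and Stein (1996). For Gaussian couplings, no such description of the ground states is available.

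## 3. Amenability and symmetry breaking

The following lemma is well known for factors of i.i.d. variables; see Kechris and Tsankov (2008). We need it under a weaker assumption.

**Lemma 3.1.** *Let $(\tau_x)_{x\in V}$ be a bounded real process with a $\Gamma$-invariant law. Suppose that $\mathbf E[\tau_o\mid\tau_z,\ z\notin\Lambda]\to0$ in $L^2$ as the finite set $\Lambda$ increases to $V$. Then*
$$\frac1d\sum_{x\sim o}\mathbf E(\tau_o-\tau_x)^2\ \ge\ 2(1-\rho)\,\mathbf E\tau_o^2.\tag{3.1}$$

*Proof.* The maps $U_\gamma\tau_x=\tau_{\gamma x}$ extend to unitary operators on the closed span of the $\tau_x$. The operator $M=d^{-1}\sum_{x\sim o}U_x$ is a self-adjoint contraction, and for every polynomial $q$,
$$q(M)\tau_o=\sum_x\big(q(P)\delta_o\big)(x)\,\tau_x.$$

Let $\chi$ be a continuous function on $[-1,1]$ that vanishes on $[-\rho,\rho]$ and is positive elsewhere. Choose polynomials $q_j\to\chi$ uniformly. Then $q_j(P)\delta_o\to0$ in $\ell^2(V)$. Hence, for every finite $\Lambda$, the limit $\chi(M)\tau_o$ lies in the closed span of $\{\tau_z:z\notin\Lambda\}$.

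By hypothesis, $\chi(M)\tau_o$ is therefore orthogonal to $\tau_o$. So the spectral measure of $\tau_o$ is carried by $[-\rho,\rho]$. This gives $\langle\tau_o,M\tau_o\rangle\le\rho\|\tau_o\|^2$, which is (3.1). ∎

Note that (3.1) passes to $L^2$ limits of jointly invariant processes.

We use some standard facts about Gibbs states at $\beta<\infty$; see Georgii (2011, Chapter 7) and Newman (1997).

- The pure states are the tail-trivial Gibbs states, and distinct pure states are mutually singular.
- Every Gibbs state is a unique mixture of pure states, obtained measurably by conditioning on the tail.
- If $\tilde J$ differs from $J$ on finitely many edges, then multiplying by $\exp(\beta\sum_e(\tilde J_e-J_e)\sigma_e)$ and normalizing maps the pure states for $J$ bijectively onto those for $\tilde J$.

For a Gibbs state $\mu$, let $\mu^e$ be the normalization of $e^{-\beta J_e\sigma_e}\mu$. This is the state with the coupling at $e$ switched off. Expectation under $\mu$ is written $\langle\cdot\rangle_\mu$.

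**Proposition 3.2.** *Let $\Gamma$ be nonamenable and $\beta_0<\beta<\infty$. Let $\mu$ be a random Gibbs state for $J$. Suppose that $(J,\mu)$ has a $\Gamma$-invariant law, and that $J_e$ is independent of $\mu^e$ for each edge $e$. Let $\alpha$ be a pure state sampled from the decomposition of $\mu$. Then a.s. $\alpha$ is not flip-invariant. Moreover, the Edwards–Anderson order parameter $\mathbf E\langle\sigma_o\rangle_\alpha^2$ is positive.*

*Proof.* Let $S$ be the event that $\alpha$ is flip-invariant, and suppose that $\mathbf P(S)>0$. The function $\mathbf P(S\mid J)$ is translation-invariant, hence constant by ergodicity. So $\mathbf E[J_e^2\mid S]=1$.

Fix $e$, and put $b_e=\langle\sigma_e\rangle_\alpha$ and $Q_e=\mathbf E[b_e^2\mid S]$. Let $I(\sigma)$ indicate that the pure component of $\mu^e$ containing $\sigma$ is flip-invariant. Reweighting by a function of $\sigma_e$ does not affect flip-invariance, so $\mathbf E[b_e\mathbf 1_S\mid J,\mu]=\langle\sigma_eI\rangle_\mu$.

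With $\mu^e$ held fixed, the derivative of $\langle\sigma_eI\rangle_\mu$ in $J_e$ is $\beta\big(\langle I\rangle_\mu-\langle\sigma_eI\rangle_\mu\langle\sigma_e\rangle_\mu\big)$. Gaussian integration by parts and the Cauchy–Schwarz inequality give
$$\sqrt{Q_e}\ \ge\ \mathbf E[J_eb_e\mid S]\ =\ \beta\,\mathbf E\big[1-b_e\langle\sigma_e\rangle_\mu\mid S\big]\ \ge\ \beta\big(1-\sqrt{Q_e}\big).$$
Thus $\sqrt{Q_e}\ge\beta/(1+\beta)>\sqrt\rho$.

Now condition on $S$, sample $\sigma,\sigma'$ independently from $\alpha$, and set $\tau_x=\sigma_x\sigma'_x$. The conditional expectation of $\tau_o$, given $\alpha$ and both configurations outside $\Lambda$, is a product of two reverse martingales. Each tends to $\langle\sigma_o\rangle_\alpha=0$, since $\alpha$ is tail-trivial. So Lemma 3.1 applies. As $\mathbf E[\tau_o\tau_x\mid S]=Q_{\{o,x\}}$, it says that the average of $Q_e$ over the edges at $o$ is at most $\rho$. This is a contradiction.

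If $\langle\sigma_o\rangle_\alpha=0$ a.s., the same argument applies with $S$ the whole space and $I=1$. ∎

The proposition applies to periodic states. Indeed, pass to a further subsequence along which the couplings and the Gibbs measure of $G_n$, seen from a uniform vertex, converge jointly in law to some $(J,\mu)$. On $G_n$, the measure $\mu^e$ is a function of the couplings other than $J_e$. The map $(J,\mu)\mapsto\mu^e$ is continuous, so the independence persists in the limit. Finally, $\nu_J=\mathbf E[\mu\mid J]$.

## 4. Covariant families of states

The results of the introduction follow from the next theorem.

**Theorem 4.1.** *Let $\Gamma$ be nonamenable, and let $F$ be a covariant family on $G$. Then each of the following is impossible.*

*(a) $G=X\times Y$ as in Theorem 1.3.*

*(b) For some $\beta<\infty$, the set $F(J)$ is a.s. the set of all pure states.*

*(c) For some $\beta\le\infty$, the set $F(J)$ has positive expected weight in the decomposition of a periodic state into pure states.*

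*Proof of Theorems 1.1–1.3.* By ergodicity, the number of pure states is a.s. constant. Suppose that it is finite, with $\beta_0<\beta<\infty$, and let $\mu$ be a uniformly chosen pure state. Given $J$, the state $\mu^e$ is uniform among the pure states for the couplings with $J_e$ replaced by 0. So it is independent of $J_e$. By Proposition 3.2, no pure state is flip-invariant. The pure states thus form a covariant family, contrary to (b). This proves Theorem 1.1.

In the decomposition of a periodic state, the largest weight of an atom is a.s. constant. Suppose that it is positive. The atoms of that weight form a finite set that is covariant under translations and gauge transformations. None of them is flip-invariant: this is clear for $\beta=\infty$, and otherwise follows from Proposition 3.2. This contradicts (c) and proves Theorem 1.2.

The first assertion of Theorem 1.3 is (a). The second follows because a finite set of all ground states would be a covariant family. ∎

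Fix a covariant family $F$. Its size $N$ is a.s. constant. Taking $s\equiv-1$ shows that $F(J)$ is closed under the flip, which we write as $\mu\mapsto-\mu$.

List the spin patterns on the balls $B(o,k)$ in a fixed order, with $k$ increasing. For $x\in V$, order the members of $F(J)$ lexicographically by the probabilities they give to these patterns, translated to $x$. This defines a bijection $\ell_x:F(J)\to\{1,\dots,N\}$. The permutations
$$\pi_{xy}=\pi_{xy}(J)=\ell_y\circ\ell_x^{-1}$$
are equivariant functions of $J$, and they cancel around closed walks:
$$\pi_{yz}\,\pi_{xy}=\pi_{xz}.\tag{4.1}$$

Let $\iota_y$ be the involution $\ell_y(\mu)\mapsto\ell_y(-\mu)$, which has no fixed points. Call $x$ *$r$-resolved* if the members of $F(J)$ have distinct marginals on $B(x,r)$. The probability of this tends to 1 as $r\to\infty$.

**Lemma 4.2.** *Suppose that $s=-1$ on $B(x,r)$ and $s=1$ on $B(y,r)$. Almost surely, the event $D$ that $x$ and $y$ are both $r$-resolved holds for $J^s$ iff it holds for $J$. On $D$,*
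$$\iota_y(J^s)=\iota_y(J)\quad\text{and}\quad\pi_{xy}(J^s)=\iota_y(J)\,\pi_{xy}(J).$$

*Proof.* For $\mu\in F(J)$, the measure $s\mu\in F(J^s)$ agrees with $-\mu$ on $B(x,r)$ and with $\mu$ on $B(y,r)$. So $F(J^s)$ and $F(J)$ have the same marginals on each of these balls. On $D$, the marginals determine the labels. Thus $s\mu$ has label $\ell_x(-\mu)$ at $x$ and label $\ell_y(\mu)$ at $y$, and the identities follow. ∎

*Proof of Theorem 4.1(a).* Choose $y_n\in Y$ at distance $2n+2$ from $o$, and consider the two slabs
$$X\times B_Y(o,n)\quad\text{and}\quad X\times B_Y(y_n,n).$$
Let $J'$ agree with $J$ on the edges inside these slabs, and be resampled independently on all other edges. For $x\in X$, let $v_x=\pi_{(x,o),(x,y_n)}$, and define
$$A_n=\{x\in X:v_x(J)=v_x(J')\}.$$
Given the couplings inside the slabs, $v_o(J)$ and $v_o(J')$ are i.i.d. Hence $\mathbf P(o\in A_n)\ge1/N!$.

For a neighbour $x$ of $o$ in $X$, applying (4.1) around a rectangle gives
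$$v_x=\pi_{(o,y_n),(x,y_n)}\;v_o\;\pi_{(x,o),(o,o)}.$$
The last factor can be approximated in probability by functions of finitely many couplings, and these lie in the first slab once $n$ is large. By translation invariance, the same holds for the first factor and the second slab. So, with probability tending to 1, both outer factors are the same for $J$ and $J'$. In that case $o\in A_n$ iff $x\in A_n$.

The process $\mathbf 1_{A_n}(x)-\mathbf P(o\in A_n)$ on $X$ is an equivariant function of i.i.d. variables. It is therefore an $L^2$ limit of centred, finitely dependent processes, and it satisfies (3.1) on $X$. So its variance tends to 0, and the lower bound above forces $\mathbf P(o\in A_n)\to1$.

Now let $s=-1$ on the first slab and $s=1$ elsewhere. The pair $(J,(J')^s)$ has the same law as $(J,J')$. By Lemma 4.2 with $r=n$, we have $v_o((J')^s)\ne v_o(J')$ with probability tending to 1. These cannot both equal $v_o(J)$, so $\limsup\mathbf P(o\in A_n)\le1/2$. This is a contradiction. ∎

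For the other two cases, we hide a few couplings. Let $H\subset E$ contain each edge independently with probability $t>0$, independently of $J$. Write $K=(H,J|_{E\setminus H})$, and put
$$q_y=\max_{i,j}\mathbf P\big(\pi_{oy}(i)=j\mid K\big).$$

**Lemma 4.3.** *For every $t>0$, we have $\mathbf E(q_y-\tfrac12)^+\to0$ as $y\to\infty$.*

*Proof.* Fix $r,m\ge1$, and let $y$ be at distance at least $2r+m$ from $o$. Let $D$ be the event that $o$ and $y$ are $r$-resolved, and define
$$f=\mathbf 1_D\big(\mathbf 1\{\pi_{oy}(i)=j\}-\mathbf 1\{\pi_{oy}(i)=\iota_y(j)\}\big).$$
The two events in braces are disjoint, so
$$\mathbf P\big(\pi_{oy}(i)=j\mid K\big)\le\tfrac12+\tfrac12\mathbf E[f\mid K]+\mathbf P(D^c\mid K).$$

Expand $f$ in the signs of the couplings:
$$f=\sum_{L}c_L(|J|)\prod_{e\in L}\operatorname{sgn}J_e,$$
where $L$ ranges over finite sets of edges. By Lemma 4.2, for $r\le k<r+m$, reversing the couplings on $\partial B(o,k)$ reverses $f$. These $m$ boundaries are disjoint, and $c_L=0$ unless $L$ meets all of them. So only sets with $|L|\ge m$ contribute.

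Conditioning on $K$ kills every term for which $L$ meets $H$. Therefore
$$\mathbf E\big[\mathbf E[f\mid K]^2\big]\le\sum_L(1-t)^{|L|}\,\mathbf Ec_L^2\le(1-t)^m.$$
It follows that $\mathbf E(q_y-\frac12)^+\le\mathbf P(D^c)+N^2(1-t)^{m/2}$. This is small when $r$ and $m$ are large. ∎

*Proof of Theorem 4.1(b) and (c).* In case (b), sample $\sigma$ from the uniform mixture of the pure states. In case (c), sample it from the periodic state. Let $\alpha=\alpha(J,\sigma)$ be the pure component containing $\sigma$, so that $w=\mathbf P(\alpha\in F(J))>0$.

Put $\lambda_x=\ell_x(\alpha)$ if $\alpha\in F(J)$, and $\lambda_x=0$ otherwise. Extend all permutations by fixing 0. Then
$$\lambda_y=\pi_{xy}(J)\,\lambda_x\qquad\text{for all }x,y.\tag{4.2}$$

**Step 1: Two layers.** Let $J'$ and $\xi$ be independent Gaussian arrays, independent of $H$. Set $J=\xi$ on $H$ and $J=J'$ off $H$. Given these variables, sample $\sigma$ for $J$ and $\sigma'$ for $J'$, independently.

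In case (c), we do this on the finite models and pass to a subsequential limit. The probability of every *local* event, meaning one that depends on finitely many coordinates, then converges. This holds because the law of the Gaussian coordinates is fixed and the other coordinates take finitely many values.

In both cases we obtain an invariant law on $G$, under which $(J,\sigma)$ and $(J',\sigma')$ each have the original distribution. Define $\lambda'$ from $(J',\sigma')$, and let
$$A=\{x:\lambda_x=\lambda'_x\ne0\}.$$

We claim that
$$\mathbf P(o\in A)\ge w^2/N.\tag{4.3}$$
In case (b), $\lambda_o$ and $\lambda'_o$ are i.i.d. given $K$, so (4.3) follows from the Cauchy–Schwarz inequality. In case (c), apply the same argument on $G_n$ to a local approximation of $\lambda_o$. Then let $n\to\infty$, and let the error of approximation tend to 0.

Fix $\delta\in(0,1)$. Each $\pi_{ox}$ is approximable by functions of finitely many couplings. So we may choose $t>0$ such that $\mathbf P(\pi_{ox}(J)\ne\pi_{ox}(J'))\le\delta$ for all $x\sim o$. When the two permutations agree, (4.2) in both layers shows that $o\in A$ iff $x\in A$. This resembles the rectangle argument, and it gives
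$$\mathbf P\big(\mathbf 1_A(o)\ne\mathbf 1_A(x)\big)\le\delta\qquad\text{for }x\sim o.\tag{4.4}$$

Put $\varepsilon=17\delta/(1-\rho)$. In the next two steps we use nonamenability to construct a random set $C\subset V$, jointly invariant with the other variables, such that
$$\mathbf P(o\in A\triangle C)\le\varepsilon,\qquad\text{and $\xi$ is independent of }(H,J',\sigma',C).\tag{4.5}$$

**Step 2: Construction of $C$ in case (b).** For finite $\Lambda\subset V$, let $\mathcal T_\Lambda$ be generated by $H,J',\sigma'$, the spins $\sigma_z$ with $z\notin\Lambda$, and the $\xi_e$ with $e$ not meeting $\Lambda$. Let $\mathcal T=\bigcap_\Lambda\mathcal T_\Lambda$, and define
$$\tau_x=\mathbf 1_A(x)-\mathbf P(x\in A\mid\mathcal T),\qquad C=\{x:\mathbf P(x\in A\mid\mathcal T)>\tfrac12\}.$$

If $\{o\in A\}$ is replaced by a local event, the resulting process satisfies the hypothesis of Lemma 3.1, by reverse martingale convergence. By approximation, $\tau$ satisfies (3.1). The left side of (3.1) is at most $\delta$ by (4.4). Hence
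$$\mathbf P(o\in A\triangle C)\le4\,\mathbf E\tau_o^2\le2\delta/(1-\rho).$$

It remains to show that $\xi$ is independent of $\mathcal T$. An event in $\mathcal T$ is unaffected by changing finitely many $\xi_e$ or finitely many spins of $\sigma$. Its conditional probability given $(H,J',\sigma',\xi)$ is the fraction of the pure states for $J$ that give it probability 1.

Changing finitely many $\xi_e$ replaces each pure state by an equivalent measure, so this fraction does not change. By Kolmogorov's zero–one law, it is a.s. a function of $(H,J',\sigma')$. Since $\xi$ is independent of that triple, (4.5) follows.

**Step 3: Construction of $C$ in case (c).** Choose a local event, determined within some radius $R$, that differs from $\{o\in A\}$ with probability at most $\delta$. Let $f_n$ be the indicator of the set of $R$-good vertices of $G_n$ at which this event occurs.

Let $P_n=I-\Delta_n/d$, where $\Delta_n$ is the graph Laplacian of $G_n$. By (4.4),
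$$\limsup_n\frac{\mathbf E\langle f_n,(I-P_n)f_n\rangle}{|V_n|}\le\frac{3\delta}2.$$
Let $\Pi_n$ be the spectral projection of $P_n$ onto the eigenvalues greater than $\theta=(1+\rho)/2$. Then
$$\limsup_n\frac{\mathbf E\|f_n-\Pi_nf_n\|^2}{|V_n|}\le\frac{3\delta}{1-\rho}.$$

For every $j$, we have $\operatorname{tr}(P_n^{2j})/|V_n|\to P^{2j}(o,o)\le\rho^{2j}$. Hence $\limsup\operatorname{rank}(\Pi_n)/|V_n|\le(\rho/\theta)^{2j}$ for all $j$, so $\operatorname{rank}(\Pi_n)=o(|V_n|)$. The ball of radius $|V_n|^{1/2}$ in the range of $\Pi_n$ therefore has a net of mesh $(\delta|V_n|)^{1/2}$ with at most
$$(3/\sqrt\delta)^{\operatorname{rank}\Pi_n}=e^{o(|V_n|)}$$
points.

Let $z_n$ be a net point nearest to $\Pi_nf_n$, and put $C_n=\{x:z_n(x)>1/2\}$. The number of vertices at which $\mathbf 1_{C_n}\ne f_n$ is at most
$$4\|f_n-z_n\|^2\le4\|f_n-\Pi_nf_n\|^2+4\delta|V_n|.$$
Pass to a further subsequence along which $C_n$ converges jointly with the other variables, and call the limit $C$. Then
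$$\mathbf P(o\in A\triangle C)\le\frac{12\delta}{1-\rho}+4\delta+\delta\le\varepsilon.$$

To prove independence, let $g$ be a bounded local function of $(H,J',\sigma',C)$, and let $h$ be a bounded local function of $\xi$ with mean zero. On $G_n$, condition on $(H,J',\sigma')$, and put a deterministic set in place of $C_n$. Consider $|V_n|^{-1}\sum_xg_xh_x$, where the sum is over the vertices that are good at the relevant radius, and $g_x,h_x$ are the functions evaluated around $x$.

This average has mean zero, and changing one $\xi_e$ changes it by $O(1/|V_n|)$. By the bounded differences inequality (McDiarmid 1989), for each $\eta>0$ its absolute value exceeds $\eta$ with probability at most $2e^{-c|V_n|}$. Here $c>0$ depends only on $\eta,g,h$ and $d$.

The set $C_n$ lies in a deterministic collection of $e^{o(|V_n|)}$ sets. By a union bound, the average computed with $C_n$ tends to 0 in probability. Thus $\mathbf E[gh]=0$ in the limit, which proves (4.5).

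**Step 4: Distant vertices.** Let $y$ be the position after $2k$ steps of an independent simple random walk from $o$. By invariance and the symmetry of the walk,
$$p:=\mathbf P(o,y\in C)=\mathbf E\big[(P^k\mathbf 1_C)(o)^2\big]\ge\mathbf P(o\in C)^2.$$

Consider the event
$$\mathcal E=\{o,y\in C,\ \ \lambda'_o\ne0,\ \ \pi_{oy}(J)\lambda'_o=\lambda'_y\}.$$
By (4.2), it occurs whenever $o$ and $y$ both lie in $A\cap C$. So $\mathbf P(\mathcal E)\ge p-2\varepsilon$.

On the other hand, $C$ and $\lambda'$ are determined by $(H,J',\sigma',C)$. By (4.5), the conditional law of $J$ given these variables is its conditional law given $K$. Hence
$$\mathbf P(\mathcal E)\le\mathbf E\big[q_y\mathbf 1\{o,y\in C\}\big]\le\frac p2+\mathbf E(q_y-\tfrac12)^+.$$
As $k\to\infty$, the vertex $y$ tends to infinity in probability, and the last term tends to 0 by Lemma 4.3. We conclude that $\mathbf P(o\in C)^2\le4\varepsilon$.

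Together with (4.3) and (4.5), this gives
$$w^2/N\le\varepsilon+2\sqrt\varepsilon.$$
The left side does not depend on $\delta$, and the right side tends to 0 with $\delta$. This contradiction completes the proof. ∎

**Remark.** The Gaussian law was used only in Proposition 3.2. The statements about ground states hold, with the same proofs, for every continuous symmetric coupling distribution. We do not know whether there are infinitely many ground states for every nonamenable group that is neither sofic nor a product. Theorem 1.2 also does not determine whether the many states coexist in a single finite volume, as replica symmetry breaking predicts.
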